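# Hofer-small perturbations destroy entropy in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alves and Meiwes proved that topological entropy is lower semicontinuous for Hofer's metric on surfaces, answering a question of Polterovich in dimension two. We show that the answer is negative in every higher even dimension. From dimension six on, even the entropy of a uniformly hyperbolic set is unstable. This disproves the conjecture that barcode entropy is Hofer lower semicontinuous. Lower semicontinuity of topological entropy fails on a Hofer-dense set on every closed symplectic manifold of dimension at least twelve.

## 1. Introduction

All diffeomorphisms are $C^\infty$. Let $M$ be a closed symplectic manifold, $d_H$ the Hofer metric on $\mathrm{Ham}(M)$, and $h$ topological entropy. Polterovich asked whether $h$ is lower semicontinuous for $d_H$ (see [AM, ADMP]). Put
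$$h_*(\varphi)=\lim_{\varepsilon\to0}\ \inf\{h(\psi): d_H(\varphi,\psi)<\varepsilon\}.$$
The question is whether $h_*=h$.

**Previous results.** On surfaces the answer is yes, by Alves–Meiwes [AM]. Hutchings [Hu] extended this to area-preserving surface maps, and Alves–Meiwes–Sohn [AMS] to a spectral distance. Large Hofer balls of positive entropy on surfaces appear in [CM, Gru], and a generic analogue for three-dimensional Reeb flows appears in [ADMP]. All these results use low-dimensional topology. The standard examples of entropy collapse in higher dimensions use attractors [Da, §2], so they are not Hamiltonian.

In higher dimensions, the evidence for stability came from the barcode entropy $\hbar$ of Çineli–Ginzburg–Gürel [CGG]. Let $b_\delta(\varphi)$ count the bars longer than $\delta$ in the Floer barcode, over $\mathbb F_2$ and all free homotopy classes. Then
$$\hbar(\varphi)=\lim_{\delta\to0}\limsup_{n\to\infty}\tfrac1n\log^+ b_\delta(\varphi^n).$$
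On closed monotone manifolds, including aspherical ones, they proved that every compact hyperbolic set $\Lambda$ satisfies
$$h(\varphi|_\Lambda)\le\hbar(\varphi)\le h(\varphi).\tag{1}$$
Barcodes are Hofer continuous, and the 2026 survey [CGGM, Problem 7.5] says: "It is tempting to conjecture that barcode entropy is lower semi-continuous with respect to the Hofer or spectral distance." To my knowledge, both this conjecture and Polterovich's question were open above dimension two.

**New results.** By (1), if $h_*(\varphi)<\hbar(\varphi)$, then neither $h$ nor $\hbar$ is lower semicontinuous at $\varphi$.

**Theorem A.** *Let $M$ be a torus of dimension at least $4$, with a constant symplectic form that is not a multiple of a rational one. For every $c>0$ there is $\varphi\in\mathrm{Ham}(M)$ with $h(\varphi)\ge c$ that is a Hofer limit of Hamiltonian diffeomorphisms of zero entropy.*

**Theorem B.** *In every even dimension at least $6$ there is a closed aspherical symplectic manifold $M$ with the following property. For every $c>0$, some $\varphi\in\mathrm{Ham}(M)$ has a locally maximal hyperbolic set $\Lambda$ with*
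$$h_*(\varphi)\le h(\varphi|_\Lambda)-c.$$

**Theorem C.** *For every $\eta>0$ there are a closed aspherical symplectic manifold $M$ and $\varphi\in\mathrm{Ham}(M)$ with a locally maximal hyperbolic set $\Lambda$ of positive entropy such that*
$$h_*(\varphi)\le\eta\, h(\varphi|_\Lambda).$$

**Theorem D.** *Let $M$ be any closed symplectic manifold of dimension at least $12$, and let $c>0$. The set of $\varphi$ with $h_*(\varphi)\le h(\varphi)-c$ is Hofer dense in $\mathrm{Ham}(M)$. If $M$ is monotone, so is the set of $\varphi$ with $h_*(\varphi)\le\hbar(\varphi)-c$.*

The spectral distance is at most $d_H$, so these are also counterexamples for the spectral distance.

**The idea.** There are chaotic maps $W$ whose powers have bounded Hofer norm. Thus $N$ steps of $W$ can be undone at a cost of $O(1/N)$ per step. A single perturbed map can do this if it has a clock telling it which step to perform. Our clock is a second factor with Poisson-commuting coordinates, so that reading it does not disturb it. The correction is impossible over short periodic orbits of the clock, but there the clock contributes no entropy.

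The commutator and spreading tricks of Section 2 go back to Sikorav [Si] and Eliashberg–Polterovich [EP]. We use Krieger's markers [Kr] and sets with small boundary as in [Li]. The clocks were suggested by the failure of Lagrangian Poincaré recurrence [BS, Sc]. Section 7.3 adapts the crossing energy method of [CGG] to a non-hyperbolic setting.

## 2. Tools

We use $\iota_{X_H}\omega=dH$, write $\theta$ for time, and write $\|H\|$ for the supremum norm. The time-one map of $H$ has Hofer norm at most $2\|H\|$.

We need three facts about entropy.

**(E1)** [Bo, LW] If $\pi$ is a factor map from $S$ to $B$ between compact systems, then
$$h(S)\le\sup_{\mu\text{ ergodic}}\Big(h_\mu(B)+\int h(S,\pi^{-1}q)\,d\mu(q)\Big).$$
In particular, the entropy of a compact family of maps is the supremum of their entropies. An extension by affine maps of a torus with linear part $A$ adds at most $h(A)$. An extension adds nothing if it moves the fibres by a product of fixed autonomous surface flows, for bounded times depending only on the base point, because such flows have zero entropy.

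**(E2)** [Yo] On a closed manifold, $h$ is upper semicontinuous in the $C^\infty$ topology.

**(E3)** [Yo, Gr, Bu] Let $\mathcal K$ be a $C^\infty$-compact set of diffeomorphisms of a closed manifold $Y$, and let $\delta>0$. There is $\varepsilon_0>0$ such that every sequence $f_1,f_2,\dots$ in $\mathcal K$ has entropy at most $\delta+\limsup\frac1n\log c_n$. Here $c_n$ is the least number of sets covering $Y$ whose images under $\mathrm{id},f_1,\dots,f_n\cdots f_1$ all have diameter less than $\varepsilon_0$.

Fact (E3) is the vanishing of tail entropy. It is usually stated for one map, but its proof iterates the one-step Yomdin–Gromov lemma and applies equally to sequences. At a sufficiently small scale, each $L$-Lipschitz map from a $C^\infty$-compact set multiplies the number of unit $C^r$ reparametrizations of a dynamical ball by at most $C(r,\dim Y)L^{\dim Y/r}$. One takes $r$ large and applies this to long blocks of the sequence.

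**Lemma 1.** *Let $\varphi$ be a symplectomorphism. Let $G$ be a Hamiltonian supported in a compact set $\Delta$ such that $\Delta,\varphi\Delta,\dots,\varphi^{N-1}\Delta$ are disjoint, and let $\Theta$ be its time-one map. Then $\varphi\Theta$ is symplectically conjugate to $\varphi\overline\Theta$, where $\overline\Theta$ is the time-one map of*
$$\overline G_\theta=\frac1N\sum_{j=0}^{N-1}G_{(j+\theta)/N}\circ\varphi^{-j}.$$
*Moreover $\|\overline G\|\le\|G\|/N$.*

*Proof.* The summands have disjoint supports, which gives the bound. Let $\Theta_j$ be the time-$j/N$ map of $G$, and put
$$g=\prod_{j=1}^{N-1}\varphi^j\,\Theta_j\Theta^{-1}\varphi^{-j}.$$
On $\varphi^j\Delta$, for $0\le j<N$, the map $g\varphi\Theta g^{-1}$ equals $\varphi^{j+1}\Theta_{j+1}\Theta_j^{-1}\varphi^{-j}$. For $j=N-1$ this uses that $\varphi^N\Delta$ misses $\varphi\Delta,\dots,\varphi^{N-1}\Delta$. Elsewhere the map equals $\varphi$. Hence it is $\varphi\overline\Theta$. ∎

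Let $b_\theta$ be the flow of a compactly supported autonomous Hamiltonian $K$ on a symplectic manifold $Y$. Let $a$ be generated by a Hamiltonian $H^a$ supported in a compact set that $b_1$ displaces. Define
$$W=[a,b_1]=a\cdot b_1a^{-1}b_1^{-1}.$$
The two factors have disjoint supports. Therefore $h(W)=h(a)$ and $W^n=[a^n,b_1]$ for all $n\in\mathbb Z$. Also, $W$ is generated by
$$H^W_\theta=H^a_\theta-H^a_{1-\theta}\circ b_1^{-1}.\tag{2}$$
The path $\theta\mapsto[a^{-n},b_\theta]$ joins the identity to $W^{-n}$. It is generated by
$$G^n_\theta=K\circ a^n-K\circ a^{-n}b_{-\theta}a^n.\tag{3}$$
Thus $\|G^n\|\le2\|K\|$ **for every $n$**. If $a=\mathrm{id}$, then $G^n=0$.

Below, $Y$ is an open rectangle $D$, or the product of $D$ with a closed manifold. When computing entropy we include $D$ in a two-torus and extend by the identity. We fix $K$ on $D$ and a closed disc $D_0\subset D$ displaced by $b_1$.

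For any $c$, we can choose $H^a$ supported in $D_0$ so that $a$ has a horseshoe $\Lambda_a$ conjugate to a full shift of entropy at least $c$. It suffices to take a high power of a map with a transverse homoclinic point.

## 3. The construction

Let $B$ be an affine diffeomorphism of a torus $Q$; this is the clock. Let $N\ge2$, and let $U\subset Q$ be a Borel set such that $U,BU,\dots,B^{N-1}U$ are disjoint.

Fix $m\ge N$. For $N\le n\le m$, let $U_n$ be the set of points of $U$ with first return time $n$. The sets $B^jU_n$, $0\le j<n$, are disjoint. Let $E$ be the complement of their union. Put $\ell=n-j$ on $B^jU_n$ for $1\le j<n$, and $\ell=0$ elsewhere.

Choose smooth functions $\chi_n:Q\to[0,1]$ supported in the interior of $U_n$, and set
$$Z=\bigcup_n\{q\in U_n:\chi_n(q)\ne1\},\qquad G_\theta(q,y)=\sum_n\chi_n(q)\,G^n_{\theta\chi_n(q)}(y).\tag{4}$$
Then $\|G\|\le2\|K\|$. For fixed $q$, the time-one map $\Theta_q$ of $G(q,\cdot)$ is $[a^{-n},b_{\chi_n(q)}]$ if $q\in U_n$, and the identity otherwise. Define
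$$w(q)=W\Theta_q,\qquad S(q,y)=(Bq,w(q)y).$$
We have $w=W^{1-n}$ on $U_n\setminus Z$, and $w=W$ off $\bigcup U_n$. Consequently
$$W^{\ell(Bq)}\,w(q)\,W^{-\ell(q)}=\begin{cases}\mathrm{id},&q\notin E\cup Z,\\ W,&q\in E,\\ W^n[a^{-n},b_{\chi_n(q)}],&q\in Z\cap U_n.\end{cases}\tag{5}$$

We will use this in the following situation. The manifold $M$ contains an open symplectic product $X\times Y$, where $X$ is a torus with a constant symplectic form. On this set, $\varphi\in\mathrm{Ham}(M)$ equals $F\times W$ with $F$ affine. Finally, $\pi:X\to Q$ is a surjective homomorphism with connected kernel and $\pi F=B\pi$.

Let $\Theta\in\mathrm{Ham}(M)$ be generated by $G_\theta(\pi x,y)$. It has two properties.

**(P1)** By Lemma 1, $\varphi\Theta$ is conjugate to a map within Hofer distance $4\|K\|/N$ of $\varphi$.

**(P2)** If the components of $\pi$ Poisson commute, then $\varphi\Theta|_{X\times Y}$ is an extension of $S$. The fibre maps are affine, with the same linear part as $F$ has on $\ker\pi$.

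Indeed, in (P2) the flow preserves $\pi$ and commutes with translations by $\ker\pi$.

## 4. Proof of Theorem A

**The map.** There is a primitive character $s:M\to\mathbb R/\mathbb Z$ whose symplectic gradient $X_s$ is not a multiple of a rational vector. Otherwise, comparing $X_s$, $X_{s'}$ and $X_{s+s'}$ for independent characters shows that all the multipliers are commensurable. Then $\omega$ would be a multiple of a rational form.

Extend $s$ to a basis of characters, and choose a member $\tau$ with $d\tau(X_s)\neq0$. The subtorus $X=\{\tau=s=0\}$ is symplectic. Let $v,v'$ be the basis of its symplectic orthogonal dual to $d\tau,ds$. Then $v$ is a multiple of $X_s$. The map
$$(x,\tau,s)\mapsto x+\tau v+sv'$$
embeds a symplectic product $X\times D$ in $M$, where $D=(0,1)\times(-\frac14,\frac14)$.

Choose a function $g(s)$ whose Hamiltonian vector field equals $v$ for $|s|\le\frac14$. Its time-one map $\varphi_0$ is a translation on each level of $s$, so it has zero entropy. On $X\times D$ it equals $F\times\mathrm{id}$. Here $F$ is a translation of infinite order, because $v$ is not rational. So some primitive character $\pi:X\to\mathbb R/\mathbb Z$ semiconjugates $F$ to an irrational rotation $Bq=q+\beta$.

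Take $h(a)\ge c$ and put $\varphi=\varphi_0\circ(\mathrm{id}\times W)$. Then $h(\varphi)\ge c$.

**First correction.** Fix $N$. Let $U=[0,\beta')$, where $\beta'$ lies in the orbit of $0$ and is so small that $U,\dots,B^{N-1}U$ are disjoint. Return times are bounded, so $E=\emptyset$ for large $m$. For some $L$, all discontinuities of $\ell$ and of the indicators $1_{U_n}$ lie in $\{i\beta:|i|<L\}$.

For small $\delta$, the intervals $I_i=[i\beta-\delta,i\beta+\delta]$, $|i|\le L+1$, are disjoint. Choose $\chi_n$ equal to $1_{U_n}$ outside the middle halves of the $I_i$ with $|i|<L$, and with $\chi_n(i\beta+\delta\xi)$ independent of $\delta$ for $\xi\in[-1,1]$. Let $\Theta$ be the resulting correction.

Define $\Gamma:\mathbb R/\mathbb Z\to\mathrm{Ham}_c(D)$ to be $W^{-\ell}$ outside $I_{-L+1}\cup\dots\cup I_L$. On those intervals define it successively by
$$\Gamma(q+\beta)=w(q)\Gamma(q),\qquad q\in I_{-L}\cup\dots\cup I_{L-1}.$$
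By (5), $\Gamma=W^{-\ell}$ near the endpoints of every interval. Since $\ell$ is constant on $I_{-L}$, it follows that $\Gamma$ is smooth. Again by (5), the displayed identity holds for every $q\notin I_L$. On $I_L$ we can write
$$\Gamma(q+\beta)=w(q)\gamma(\xi)\Gamma(q),\qquad q=L\beta+\delta\xi.$$
Here $\gamma$ is a smooth loop in $\mathrm{Ham}_c(D)$, equal to the identity near $\xi=\pm1$, and **independent of $\delta$**.

**Second correction.** The group $\mathrm{Ham}_c(D)$ is contractible, by Smale's theorem [Sm] and Moser's argument. Choose a smooth homotopy $\gamma_\theta$ from the constant loop to $\gamma$, trivial near $\xi=\pm1$. Let $G'_\theta(\xi,\cdot)$ be the compactly supported Hamiltonian generating $\theta\mapsto\gamma_\theta(\xi)$.

Let $\Theta'$ be generated by $G'_\theta((\pi x-L\beta)/\delta,\,y)$. This Hamiltonian is supported over $I_L$, and its norm does not depend on $\delta$. The number of consecutive disjoint iterates of $I_L$ tends to infinity as $\delta\to0$. So for small $\delta$, Lemma 1 shows that $\varphi\Theta\Theta'$ is conjugate to a map within distance $1/N$ of $\varphi\Theta$.

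By (P1) and conjugation invariance of $d_H$, a conjugate of $\varphi\Theta\Theta'$ lies within distance $(4\|K\|+1)/N$ of $\varphi$.

Outside $X\times D$ we have $\varphi\Theta\Theta'=\varphi_0$. Inside, it is an extension by translations of
$$(q,y)\mapsto\big(q+\beta,\ \Gamma(q+\beta)\Gamma(q)^{-1}y\big),$$
which is conjugate to $B\times\mathrm{id}$. Thus $h(\varphi\Theta\Theta')=0$. ∎

## 5. Hyperbolic clocks

Fix $A\in SL(2,\mathbb Z)$ with trace greater than $2$, and put $\lambda=h(A)$. Let $B=A\times\dots\times A$ on $Q=(\mathbb T^2)^d$, so that $h(B)=d\lambda$. The next proposition replaces the sum of the entropies of $B$ and $W$ by their maximum.

**Proposition 2.** *Let $a_\rho$ be a smooth family of maps as in Section 2, parametrized by a closed cube, and let $h_0=\sup_\rho h(a_\rho)$. For every $N\ge2$ and $\varepsilon>0$, one can choose $U$, $m$ and $\chi_n$, independently of $\rho$, so that*
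$$h(S_\rho)\le\max\{d\lambda,h_0\}+\varepsilon\quad\text{for all }\rho.$$

*Proof.* Pull the family back by a smooth surjection from a torus, and include the parameter in $Y$. Then $W$ is a single diffeomorphism of a closed manifold, with entropy $h_0$. Take $m=2N-1$ and fix $\delta>0$.

*Step 1: an entropy bound.* Since $\ell$ is bounded, replacing $w$ by the left side of (5) does not change fibre entropies. The maps in (5) lie in the compact set
$$\mathcal K=\{W\}\cup\{W^n[a^{-n},b_\theta]:N\le n<2N,\ 0\le\theta\le1\}.$$
This set does not depend on $U$ or $\chi_n$. Let $\varepsilon_0$ be given by (E3). There is $C\ge1$ such that, for every $j\ge0$, at most $Ce^{(h_0+\delta)j}$ sets cover $Y$ and have diameter less than $\varepsilon_0$ under each of $W^0,\dots,W^j$.

Consider a $B$-orbit segment with $j$ visits to $E$ and $z$ visits to $Z$. Cut it at the visits to $Z$. On each piece the maps (5) are $W$ or the identity. Pulling back and intersecting the covers for the pieces gives $c_n\le C^{z+1}e^{(h_0+\delta)j}$. By (E1), (E3) and Birkhoff's theorem,
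$$h(S)\le\delta+\sup_\mu\big(h_\mu(B)+(h_0+\delta)\mu(E)+\mu(Z)\log C\big),\tag{6}$$
where $\mu$ ranges over the $B$-invariant probability measures.

*Step 2: sets with small boundary.* Let $\mathcal A$ be the $B$-invariant algebra of Borel sets whose boundary is null for every invariant measure. We claim that it contains all boxes with irrational endpoints.

A coordinate circle in $\mathbb T^2$ at an irrational level contains no periodic point of $A$, hence no atom of an invariant measure. Its distinct iterates meet in finite sets, because no nonzero power of $A$ has a rational eigenvector. The iterates are therefore disjoint modulo null sets, and so the circle is null. Projecting $Q$ to its factors proves the claim.

*Step 3: markers.* Let $\mathrm{Per}$ be the finite set of periodic points of period less than $N$, and let $O$ be an open neighbourhood of it. Cover $Q\setminus O$ by finitely many $V_j\in\mathcal A$ with $V_j\cap B^iV_j=\emptyset$ for $0<i<N$. Starting from $U^{(0)}=\emptyset$, put
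$$U^{(j)}=U^{(j-1)}\cup\Big(V_j\setminus\bigcup_{|i|<N}B^iU^{(j-1)}\Big).$$
The last set $U$ belongs to $\mathcal A$. The sets $U,\dots,B^{N-1}U$ are disjoint, and $Q\setminus O\subset\bigcup_{|i|<N}B^iU$.

A point of $E$ lies in a gap of length at least $2N$, possibly infinite, between visits of its orbit to $U$. Every time in that gap at distance at least $N$ from both ends is a visit to $O$. Hence
$$E\subset O':=\bigcup_{|i|\le N}B^i\overline O.$$

*Step 4: choosing $O$ and $\chi_n$.* Let $O$ decrease to $\mathrm{Per}$. The functions $h_\mu(B)+(h_0+\delta)\mu(O')$ are upper semicontinuous in $\mu$, since $B$ is expansive and $O'$ is closed. They decrease to
$$h_\mu(B)+(h_0+\delta)\mu(\mathrm{Per})\le\max\{d\lambda,h_0+\delta\}.$$
The inequality holds because $h_\mu(B)\le d\lambda(1-\mu(\mathrm{Per}))$. By compactness of the space of invariant measures, we can fix $O$ so that the supremum is at most $\max\{d\lambda,h_0\}+2\delta$.

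Each $U_n$ lies in $\mathcal A$. By the same compactness argument, a sufficiently small closed neighbourhood of $\bigcup\partial U_n$ has uniformly small measure. Choose $\chi_n$ so that $Z$ lies in such a neighbourhood, with $\mu(Z)\log C\le\delta$ for all $\mu$. Now (6) gives $h(S)\le\max\{d\lambda,h_0\}+4\delta$. ∎

## 6. Proofs of Theorems B and C

Let $X=(\mathbb T^2)^r$, with coordinates $(x_i,x_i')$, and let $F=A\times\dots\times A$. An invertible symmetric $r\times r$ matrix $\Sigma$ defines an $F$-invariant Poisson tensor
$$\sum_{i,j}\Sigma_{ij}\,\partial_{x_i}\wedge\partial_{x'_j},$$
and hence an invariant symplectic form $\omega_X$. This form descends to a closed two-form $\omega_{\mathcal N}$ on the mapping torus
$$\mathcal N=X\times\mathbb R\,/\,(x,\tau+1)\sim(Fx,\tau).$$
The manifold
$$M_F=\mathcal N\times\mathbb R/4\mathbb Z,\qquad\omega=\omega_{\mathcal N}+d\tau\wedge ds,$$
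is closed, symplectic and aspherical. It contains the product $X\times D$, where $D=(0,1)\times(-\frac12,\frac12)$.

Choose $g(s)$ supported in $(-2,2)$, with $|g'|\le1$ and $g'=1$ on $[-\frac12,\frac12]$. Its Hamiltonian vector field is $g'(s)\partial_\tau$. Its time-one map $\varphi_0$ equals $F\times\mathrm{id}$ on $X\times D$ and has entropy $r\lambda$.

### Proof of Theorem B

Take $r=2$ and $\Sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix}$. Let $\pi$ be the projection to the first $\mathbb T^2$. Its components Poisson commute.

Choose $a$ with a horseshoe $\Lambda_a$ of entropy at least $c$, and then an integer $k$ with $k\lambda\ge h(a)$. Put $\varphi=\varphi_0^k\circ(\mathrm{id}\times W)$. The set $\Lambda=X\times\Lambda_a$ is hyperbolic and locally maximal, and
$$h(\varphi|_\Lambda)\ge2k\lambda+c.$$

Apply Proposition 2 with $A^k$ in place of $A$ and $d=1$. By (P2), the entropy of $\varphi\Theta$ on $X\times D$ is at most
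$$k\lambda+\max\{k\lambda,h(a)\}+\varepsilon=2k\lambda+\varepsilon.$$
Elsewhere $\varphi\Theta=\varphi_0^k$. Since $N$ and $\varepsilon$ are arbitrary, (P1) gives $h_*(\varphi)\le2k\lambda$.

This settles dimension six. For higher dimensions, multiply all the maps by copies of an autonomous Hamiltonian diffeomorphism of $\mathbb T^2$ with a hyperbolic fixed point. ∎

### Proof of Theorem C

We use clocks that see all of $X$ except one two-torus, and then nest them.

Let $r\ge3$. By Moore's ergodicity theorem [Mo], $SL(r,\mathbb Z)$ acts ergodically on $SL(r,\mathbb R)/SO(r-1,1)$. This is the space of symmetric matrices of signature $(r-1,1)$ and determinant $-1$. Fix $\Sigma$ with dense orbit.

The space contains $\mathrm{diag}(\delta,\dots,\delta,-\delta^{1-r})$ for every $\delta>0$. So there are $g_j\in SL(r,\mathbb Z)$ such that the upper left $(r-1)\times(r-1)$ block of $g_j\Sigma g_j^{T}$ tends to zero. The first $r-1$ rows of $g_j$ define homomorphisms
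$$\pi_j:X\to Q=(\mathbb T^2)^{r-1},\qquad\pi_jF=B\pi_j.$$
The kernel of $\pi_j$ is a two-torus on which $F$ acts as $A$. The Poisson brackets of the components of $\pi_j$ are constants tending to zero.

Let $G$ be given by (4) and Proposition 2, and let $\Theta$ be generated by $G_\theta(\pi_jx,y)$. Then $(F\times W)\Theta$ is an affine extension, with linear part $A$, of a diffeomorphism of $Q\times Y$. That diffeomorphism converges in $C^\infty$ to $S$ as $j\to\infty$. Indeed, the $Q$-component of the projected vector field tends to zero, and its $Y$-component does not depend on $j$. Apply (E2), with the parameter included in $Y$. For large $j$ and all $\rho$,
$$h\big((F\times W_\rho)\Theta_\rho\big)\le\lambda+\max\{(r-1)\lambda,h_0\}+2\varepsilon.\tag{7}$$

Say that a closed symplectic manifold $M'$ has *type* $(h_1,h_2)$ if it carries a smooth family of Hamiltonians $H_\rho$, $\rho\in[0,1]$, with $H_0=0$ and the following properties.

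1. The time-one map of $H_1$ has a locally maximal hyperbolic set of entropy $h_1$.
2. For every $\varepsilon>0$ there is a smooth family $\widetilde H_\rho$ with $\widetilde H_0=0$ and $\|\widetilde H_\rho-H_\rho\|\le\varepsilon$, whose time-one maps all have entropy at most $h_2+\varepsilon$.

**Claim.** *If $M'$ has type $(h_1,h_2)$, then $M_F\times M'$ has type*
$$\big(h_1+r\lambda,\ \lambda+\max\{(r-1)\lambda,h_2\}\big).$$

*Proof.* Choose a function $u$ supported in $D_0$, with a nondegenerate saddle $y_0$ at level $1$. Choose a smooth $\kappa:\mathbb R\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. On $Y=D\times M'$, let $a_\rho$ be generated by
$$H^a_\rho=H_{\rho\kappa(u)}+\rho u.$$
This Hamiltonian is supported in $D_0\times M'$. Near $\{y_0\}\times M'$, the map $a_1$ is the product of the time-one maps of $u$ and $H_1$. So $a_1$ has a locally maximal hyperbolic set of entropy $h_1$.

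Choose smooth $\sigma_1,\sigma_2:[0,1]\to[0,1]$ fixing both endpoints, with $\sigma_1=1$ on the support of $\sigma_2$. Define the new family on $M_F\times M'$ by concatenating, with a fixed time reparametrization, the three Hamiltonians
$$0,\qquad H^W_{\sigma_2(\rho)},\qquad\sigma_1(\rho)g.$$
This family vanishes at $\rho=0$. At $\rho=1$ its time-one map is $F\times W_1$ on $X\times Y$. This proves property 1.

For property 2, first replace $H$ by $\widetilde H$ throughout. By (2), this changes the family by $O(\varepsilon)$. The new maps $\widetilde a_\rho$ preserve $u$, act on $M'$ by the time-one maps of $\widetilde H_{\rho\kappa(u)}$, and move the $D$-coordinate along the flow of $u$. By (E1), $h(\widetilde a_\rho)\le h_2+\varepsilon$.

Now apply (7) to the family $\widetilde a_{\sigma_2(\rho)}$. Replace the first Hamiltonian $0$ by the corresponding $\overline G$ from Lemma 1. It is smooth in $\rho$ and has norm at most $2\|K\|/N$. By (3), it vanishes where $\sigma_2=0$.

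Where $\sigma_2=0$, the resulting time-one map has entropy at most $r\lambda$. For the other parameters it is conjugate to a map that satisfies (7) on $X\times Y$ and equals $\varphi_0\times\mathrm{id}$ elsewhere. Taking $N$ large and $\varepsilon$ small proves the claim. ∎

A point has type $(0,0)$. After $r$ applications of the claim, the aspherical manifold $(M_F)^r$ has type $(r^2\lambda,(2r-1)\lambda)$. Taking $r>2/\eta$ proves Theorem C. ∎

## 7. Proof of Theorem D

### 7.1. An exact model

Use the six-dimensional example from Theorem B. The class $[\omega_X]$ is integral and $F$-invariant, so by the Wang sequence it extends to an integral class on $\mathcal N$. The restriction $H^2(\mathcal N;\mathbb R)\to H^2(X;\mathbb R)$ is injective, because $F^*-1$ is invertible on $H^1(X;\mathbb R)$. Hence $[\omega_{\mathcal N}]$ is integral.

Let $P\to\mathcal N$ be a principal $\mathbb R/\mathbb Z$-bundle with a connection form $\alpha$ satisfying $d\alpha=\omega_{\mathcal N}$, and let $R$ be its vertical generator. On the eight-manifold
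$$V=P\times\mathbb R_s\times(0,\infty)_t$$
take the exact symplectic form
$$d(t\alpha-s\,d\tau)=dt\wedge\alpha+t\omega_{\mathcal N}+d\tau\wedge ds.$$

**Lemma 3.** *For $m\ge2$, the manifold $V$ embeds symplectically in $\mathbb R^{8+2m}$ with trivial symplectic normal bundle.*

*Proof.* The bundle $TV$ is the symplectic sum of $\langle\partial_t,R\rangle$, $\langle\partial_\tau,\partial_s\rangle$ and the lift of $TX$. The last summand has the Lagrangian subbundle $\ker d\pi$, which is trivial because $A$ has positive eigenvalues. So $TV$ is symplectically trivial. Let $\iota:TV\cong V\times\mathbb C^4\to\mathbb C^{4+m}$ be the standard inclusion.

By the Smale–Hirsch theorem there is an immersion of $V$ whose differential is homotopic to $\iota$ through fibrewise injective maps. Its restriction to the closed oriented six-manifold $P$ is regularly homotopic to an embedding. For $m\ge3$ this is general position. For $m=2$, Whitney's theorem [Wh] says that the only obstruction is the normal Euler number. It vanishes because $\partial_s$ gives a nowhere zero normal field.

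Carry the two normal fields along the regular homotopy, and shrink $V$ into a thin neighbourhood of $P$. This gives a smooth embedding of $V$ with differential homotopic to $\iota$.

Now use Gromov's theorem [EM, Theorem 12.1.1]. It applies to an embedding of codimension at least four that respects the symplectic cohomology classes and whose differential is homotopic, through fibrewise injective maps, to a symplectic map $\iota$. It produces a symplectic embedding whose differential is homotopic to $\iota$ through symplectic maps. In our case the normal bundle is therefore trivial. ∎

Write $\dim M=8+2m$. By the symplectic neighbourhood theorem, for a small disc $D'\subset\mathbb R^2$ about $0$, the manifold
$$\mathcal U=P\times(-3,3)\times(\tfrac12,\tfrac32)\times(D')^m$$
embeds symplectically as a bounded open subset of $\mathbb R^{8+2m}$.

### 7.2. The map and its perturbations

Every element of $\mathrm{Ham}(M)$ is Hofer approximated by maps $f$ that are the identity on some ball. To see this, first create a fixed point by moving one point along an arc. This needs only a Hamiltonian that vanishes on the arc and is supported in a thin neighbourhood of it.

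The germ at this fixed point is joined to the identity through symplectic germs fixing the point: rescale to the linear part and use connectedness of the symplectic group. The generating Hamiltonians vanish to second order there. Cutting them off in a small ball therefore costs arbitrarily little.

Fix such an $f$. We construct a map $\varphi$ as in Theorem D arbitrarily close to it.

Choose $u\in C_c^\infty(D')$ with a nondegenerate saddle at $0$ and $u(0)=1$. Let $u_i$ denote $u$ on the $i$-th disc, and put $\rho=(t,u_1,\dots,u_m)$. Choose cutoffs with values in $[0,1]$ as follows:

- $\kappa_0(\rho)$ and $\kappa_1(\rho)$ are supported in $(\frac12,\frac32)^{m+1}$;
- $\kappa_1=1$ near $\rho_0=(1,\dots,1)$, and $\kappa_0=1$ near the support of $\kappa_1$;
- $\zeta(s)$ is supported in $(-3,3)$ and equals $1$ on $[-2,2]$.

Take $H^a$ as in Theorem B, vanishing for $\theta$ near $0$ and $1$. Let $a_\rho$ be generated by $\kappa_1(\rho)H^a$. Let $\widehat W$ and $\Phi_0$ be the time-one maps of the compactly supported Hamiltonians
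$$\kappa_1(\rho)H^W\qquad\text{and}\qquad\kappa_0(\rho)\Big(kg(s)+\zeta(s)\big(\textstyle\sum_i u_i-\tfrac12(t-1)^2\big)\Big)$$
on $\mathcal U$. Put $\Phi=\Phi_0\widehat W$. Choose the integer $k$ so large that $k\lambda\ge\sup_\rho h(a_\rho)$, that $2k\lambda\ge h(f)$, and that the $s$-derivative of the second Hamiltonian is bounded by $k$.

Consider any Hamiltonian on $\mathcal U$ depending only on time, the point of $\mathcal N$, $s$ and $\rho$. Its flow preserves $\rho$. For fixed $\rho$, it descends to the Hamiltonian flow on $\mathcal N\times(-3,3)$ for the form $t\omega_{\mathcal N}+d\tau\wedge ds$. On the fibres it acts by circle rotations and by the flows of the $u_i$, for times depending only on the point downstairs. By (E1), entropy can be computed on these slices.

For $\rho$ in the support of $\kappa_1$, the slice map of $\Phi$ is $F^k\times W_\rho$ on $X\times D$. Everywhere else it follows $\partial_\tau$, on each level of $s$, for a time of modulus at most $k$.

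Apply Proposition 2 to the family $a_\rho$ and the clock $A^k$. By (3), the Hamiltonian (4) vanishes where $\kappa_1=0$. It therefore generates a compactly supported map $\Theta$ of $\mathcal U$. The computation in Theorem B, applied on each slice, gives $h(\Phi\Theta)\le2k\lambda+\varepsilon$. Lemma 1 applies to $\Phi$ and $\Theta$, since $\Phi$ covers $A^k$ on an invariant set containing the support of this Hamiltonian.

Conjugating by a dilation, place $\Phi$ in the ball where $f=\mathrm{id}$, with arbitrarily small Hofer norm. The dilation multiplies the symplectic form and the Hamiltonians by a constant, which we suppress. Put $\varphi=f\Phi$. We have shown that
$$h_*(\varphi)\le2k\lambda.$$
The slice $\rho=\rho_0$ contains $\Lambda=X\times\Lambda_a$, so $h(\varphi)\ge2k\lambda+c$. This proves the first assertion.

### 7.3. The barcode entropy

Now let $M$ be monotone. It remains to show that $\hbar(\varphi)\ge2k\lambda+c$. The directions $R$ and $\partial_t$ are neutral, so (1) does not apply directly.

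Use the isotopy $\Phi_0^\theta\widehat W^\theta$. For $\rho$ near $\rho_0$ and $|s|<2$, its one-periodic Hamiltonian has the form
$$H=H'-\tfrac12(t-1)^2,$$
where $H'$ depends only on $\theta,\tau,s$ and the disc coordinates. So $X_H$ is $(t-1)R$ plus the horizontal lift of a time-dependent vector field $\Xi$ on
$$\mathcal B=\mathcal N\times(-2,2)\times(D')^m.$$
The field $\Xi$ does not depend on $t$. It is the Hamiltonian field of $H'$ for each of the forms $\omega_t=t\omega_{\mathcal N}+d\tau\wedge ds+\omega_{\rm std}$. Its time-one map has the hyperbolic set $\Lambda\times\{0\}$.

Let $p_n$ be the number of $n$-periodic points in this set. Then $\lim\frac1n\log p_n\ge2k\lambda+c$.

Let $x$ be one of these points, with orbit $\gamma:\mathbb R/n\mathbb Z\to\mathcal B$, and let $n$ be large. At level $t$, the return map rotates the circle over $x$ by a constant plus $n(t-1)$. Choose $t_x$ with $|t_x-1|\le1/n$ so that this rotation is trivial. We obtain a circle $\mathcal C_x$ of $n$-periodic orbits. It is Morse–Bott nondegenerate, because $x$ is hyperbolic and the rotation angle has nonzero $t$-derivative.

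For a loop $z:\mathbb R/n\mathbb Z\to\mathcal U$ with projection $v$ to $\mathcal B$, define
$$d_x(z)=\sup_\theta\big(\mathrm{dist}(v,\gamma)+|t-t_x|\big),\qquad e(z)=\|\dot z-X_H(z)\|_{L^2},$$
$$\mathcal A(z)=\int z^*(t\alpha-s\,d\tau+\beta_{\rm std})+\int H\,d\theta,$$
where $d\beta_{\rm std}=\omega_{\rm std}$. Let $\mathcal T_x$ be the component of $\{d_x\le\delta_0\}$ containing $\mathcal C_x$.

**Lemma 4.** *There are $\delta_0,C>0$, independent of large $n$ and of $x$, such that every $z\in\mathcal T_x$ satisfies*
$$d_x(z)^2\le C\big(e(z)^2+|\mathcal A(z)-\mathcal A(\mathcal C_x)|\big).\tag{8}$$
*The only periodic orbits in $\mathcal T_x$ are those of $\mathcal C_x$.*

*Proof.* All constants below are independent of $n$ and $x$. Write $v=\exp_\gamma\xi$ and $e=e(z)$.

By uniform hyperbolicity, the linearization of $\dot v-\Xi(v)$ along $\gamma$ has an exponentially decaying Green's function. Its inverse $L^2\to W^{1,2}$ is therefore uniformly bounded. The nonlinear remainder is $O(\delta_0)\|\xi\|_{W^{1,2}}$. For small $\delta_0$ this gives $\|\xi\|_{W^{1,2}}\le Ce$.

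Put $\eta=t-t_x$ and $\nu=\alpha(\dot z)-(t-1)$. Both $\|\dot\eta\|_{L^2}$ and $\|\nu\|_{L^2}$ are at most $Ce$. Let
$$\mathcal A_x(z)=\int z^*(t_x\alpha-s\,d\tau+\beta_{\rm std})+\int H'\,d\theta.$$
Substituting $t=t_x+\eta$ gives
$$\mathcal A(z)-\mathcal A(\mathcal C_x)=\big(\mathcal A_x(z)-\mathcal A_x(\mathcal C_x)\big)+\tfrac12\|\eta\|_{L^2}^2+\int\eta\nu\,d\theta.$$
Apply Stokes' theorem to a homotopy in $\mathcal T_x$. It identifies the first term on the right with the action difference between $v$ and $\gamma$ for $(\omega_{t_x},H')$. Since $\gamma$ is a critical point, this term is $O(\|\xi\|^2_{W^{1,2}})=O(e^2)$. Hence
$$\|\eta\|_{L^2}^2\le C\big(e^2+|\mathcal A(z)-\mathcal A(\mathcal C_x)|\big).$$
The embedding $W^{1,2}\subset L^\infty$ is uniform on circles of length at least one, so (8) follows.

If $e=0$, then $v=\gamma$ and $t$ is constant. By Stokes' theorem again, $\int z^*\alpha=n(t-1)$ equals $n(t_x-1)$. So $t=t_x$. ∎

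Generate $\varphi$ by composing an isotopy $f_\theta$ from the identity to $f$ with the isotopy above. On our ball, $f_\theta$ is a periodic symplectic change of coordinates. It identifies Floer cylinders near these orbits with Floer cylinders for $H$ and a one-periodic almost complex structure, and it preserves energy.

Fix a compatible almost complex structure on $M$. For each fixed $n$, consider nondegenerate regular perturbations of the $n$-periodic Floer data. Write $o(1)$ for quantities tending to zero with the perturbation. Each $\mathcal C_x$ splits into a cluster of generators.

Let $(z_\sigma)_{\sigma\in\mathbb R}$ be a Floer cylinder of energy $\mathcal E\le\delta$. If $\delta$ is small, the usual bubbling argument and elliptic bootstrapping bound all its derivatives, independently of $n$. The field $\partial_\sigma z$ solves the linearized equation, whose coefficients are then uniformly bounded. The interior elliptic estimate bounds $|\partial_\sigma z|^2$ at each point by a constant times the energy in a disc of fixed radius about that point. Integrating in $\theta$ gives
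$$\|\partial_\sigma z_\sigma\|_{L^2}^2\le C\mathcal E\quad\text{for every }\sigma.$$

Suppose that one end of the cylinder lies in the cluster of $x$, and follow the cylinder from that end. While it remains in $\mathcal T_x$, the Floer equation and the energy identity give
$$e(z_\sigma)^2\le C\mathcal E+o(1),\qquad|\mathcal A(z_\sigma)-\mathcal A(\mathcal C_x)|\le\mathcal E+o(1).$$
By (8), $d_x(z_\sigma)^2\le C'\mathcal E+o(1)$. Fix $\delta$ with $C'\delta<\delta_0^2/2$; this choice is independent of $n$ and $x$. Then the cylinder never leaves $\mathcal T_x$.

By Lemma 4 and compactness, its other end lies in the same cluster. So $\mathcal E=o(1)$, and the cylinder stays within $o(1)$ of $\mathcal C_x$. Thus the cylinders of energy at most $\delta$ with an end in the cluster are exactly those defining the local Floer complex of $\mathcal C_x$. By Poźniak's theorem [Po], the homology of this complex is $H_*(S^1;\mathbb F_2)$, of dimension two.

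Work over the Novikov valuation ring $\mathcal R$, weighting each cylinder by $T^{\mathcal E}$. The Floer complex is a direct sum of copies of $\mathcal R$, which are the infinite bars, and complexes $\mathcal R\xrightarrow{T^l}\mathcal R$, which are the bars of length $l$ [UZ].

Modulo $T^\delta$, each local complex is a direct summand of the Floer complex. Its weights are differences of local actions, so its homology over $\mathcal R$ has rank two. Hence the homology of the Floer complex modulo $T^\delta$ has a free $\mathcal R/T^\delta$-summand of rank $2p_n$.

A bar shorter than $\delta$ contributes no free summand, and any other bar contributes rank at most two. So every sufficiently small perturbation has at least $p_n$ bars of length at least $\delta$. It follows that $b_{\delta/2}(\varphi^n)\ge p_n$ for all large $n$, and $\hbar(\varphi)\ge2k\lambda+c$. ∎

## 8. What remains open

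The results above do not decide whether $\hbar$ is lower semicontinuous in dimension four. They also leave open the case of particular manifolds of dimension below twelve, such as $\mathbb{CP}^2$. Finally, by Theorem C no dimension-independent fraction of the entropy of a hyperbolic set must survive. I do not know whether a map with a horseshoe can have $h_*(\varphi)=0$.
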